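\documentclass[12pt,leqno]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{remark}[equation]{\it Remark}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\numberwithin{equation}{section}

\title{Entire Curves and Integral Points off Nef Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the complement of $q$ effective divisors whose classes are evenly
spread over a cone with $r$ nef generators.
If no $m+1$ of the divisors meet and $q>mr$, we show that the Zariski
closure of an entire curve, or of an integral point set, has dimension at
most $mr/(q-mr)$. Thus the complement is hyperbolic in both senses when $q>2mr$.
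For divisors in general position on an $n$-dimensional variety and $r\geqq 2$,
we show that it is quasi-hyperbolic when $q>nr$.
This proves both parts of a conjecture of Heier and Levin, one of them with
a smaller bound than was conjectured. The bounds are optimal.
\end{abstract}

\section{Introduction and results.}

By the theorems of Picard and Siegel, a projective curve with three points
removed has no non-constant entire curve and no infinite integral point set.
In higher dimension one asks how many divisors must be removed to get the same
conclusions. For hyperplanes, see [Fu72], [G72] and [RW91].

Noguchi and Winkelmann [NW02] gave a bound for ample divisors in terms of the
rank of the group generated by their classes. Their idea is that numerical
relations among the divisors produce a map to a semi-Abelian variety.
On a subvariety with a Zariski dense entire curve or integral point set,
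this map is controlled by the logarithmic Bloch--Ochiai theorem or by a theorem
of Vojta. Hence the divisors can have only a few distinct cut loci there.
Bounds of another kind were obtained from the Subspace Theorem by
Levin [Le09] and Autissier [A11].

For nef divisors no number is large enough, as the fibers of a projection
$\mathbf{P}^1\times\mathbf{P}^1\to\mathbf{P}^1$ show. The classes have to be
spread out. Heier and Levin [HL20] introduced the following setting.
Let $X$ be a projective variety of dimension $n\geqq1$, possibly singular,
over $\mathbf{C}$ or over a number field. Varieties are geometrically integral.
Let $E_1,\ldots,E_r$ be nef Cartier divisors whose sum is ample.
Let $D_1,\ldots,D_q$ be non-zero effective Cartier divisors with numerical classes
$$
D_i\equiv\sum_{j=1}^r a_{ij}E_j,\qquad a_{ij}\in\mathbf{R}_{\geqq0},
$$
and put $D=\sum D_i$. We assume that for every proper subset
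$T\subset\{1,\ldots,r\}$,
\begin{equation}
\label{spread}
\#\{i:\ a_{ij}=0\hbox{ for all }j\notin T\}\leqq \frac qr\,\#T .
\end{equation}
(In [HL20], $q/r$ is replaced by its integer part, which is a stronger assumption.)
The $D_i$ are {\it in general position} if any $s\leqq n$ of them meet in
dimension at most $n-s$, and no $n+1$ of them meet.

We call $X\setminus D$ {\it arithmetically hyperbolic} if every
$(D,S)$-integral point set is finite, for all number fields of definition and all
finite sets $S$ of places (see \S3).
It is {\it arithmetically quasi-hyperbolic} if there is one proper
Zariski closed subset of $X$ which contains all but finitely many points of
each such set.

\begin{conjecture}[Heier--Levin]
\label{conj}
Let the $D_i$ be in general position and defined over a number field.
\begin{enumerate}
\item[(a)] If $q\geqq r(n+1)+1$, then $X\setminus D$ is arithmetically quasi-hyperbolic.
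\item[(b)] If $q\geqq 2nr+1$, then $X\setminus D$ is arithmetically hyperbolic.
\end{enumerate}
\end{conjecture}

Using their approximation theorem for closed subschemes [HL21], Heier and Levin
proved (a) for $r\leqq3$. For larger $r$ they obtained its conclusion when
$q\geqq r(n+1)+(r-1)(r-2)/2$. They left open whether the bound in (a) is optimal.

We will prove the conjecture and its analogue for entire curves.
Call a subvariety $W\subset X$ of positive dimension {\it exceptional} if
$W\setminus\bigcup_{D_i\not\supset W}D_i$ contains a Zariski dense entire
curve or, in the arithmetic case, a Zariski dense integral point set.
Our first result does not need general position.

\begin{theorem}
\label{main}
Assume that no $m+1$ of the $D_i$ have a common point and that $q>mr$.
Let $W$ be an exceptional subvariety. Then exactly one of the $E_j$ is
numerically non-trivial on $W$, and
$$
\dim W\leqq\frac{mr}{q-mr}.
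$$
\end{theorem}

\begin{corollary}
\label{hyp}
Assume that no $m+1$ of the $D_i$ have a common point.
\begin{enumerate}
\item[(i)] Over $\mathbf{C}$, if $q>2mr$, then $X\setminus D$ is complete
hyperbolic and hyperbolically imbedded into $X$.
\item[(ii)] Over a number field, if $q>2mr$, then $X\setminus D$ is
arithmetically hyperbolic.
\item[(iii)] Over a number field $K$, if $q>2dmr$, then every $(D,S)$-integral
set of points of degree at most $d$ over $K$ is finite.
\end{enumerate}
\end{corollary}

Part (ii) with $m=n$ is Conjecture \ref{conj}, (b).
The next theorem contains (a), and lowers the conjectured bound by $r$
whenever $r\geqq2$.

\begin{theorem}
\label{quasi}
Let the $D_i$ be in general position. Assume that $q\geqq nr+1$ if $r\geqq2$,
and that $q\geqq n+2$ if $r=1$. Then over a number field $X\setminus D$ is
arithmetically quasi-hyperbolic. Over $\mathbf{C}$, all non-constant entire curves
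in $X\setminus D$ lie in one proper Zariski closed subset of $X$.
\end{theorem}

For $n\geqq2$ the bounds of Corollary \ref{hyp}, (i), (ii), and of
Theorem \ref{quasi} are optimal for every $r$. The dimension estimate is also
attained (Remark \ref{sharp}). The case $r=1$ is essentially known; see [NW02],
[Le09] and [HL21].

The proofs start from the semi-Abelian map of [NW02]. The counting of cut loci
in that paper depends on ampleness, which makes any $\dim W$ of them meet.
We replace it by an argument with two valuations that point in opposite
directions of the torus. It shows that nef divisors of numerical rank $\rho$
on an exceptional subvariety are all met by a set of $\max(2,\rho)$ points
(Theorem \ref{pierce}). Theorem \ref{main} follows from this.
For Theorem \ref{quasi} it then remains to treat subvarieties on which a single
$E_j$ survives. There we use an inequality of Autissier [A11] and
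Ru--Vojta [RV20], which we extend from properly intersecting divisors to
divisors in general position.

Our bounds depend on $r$, as they must for nef divisors. For ample divisors,
Levin [Le09] conjectured that $q>2m$ gives arithmetic hyperbolicity whatever
the rank. We do not prove that conjecture.

\section{Boundary divisors and semi-Abelian varieties.}

In this section $W$ is a projective variety of dimension $k\geqq1$ over
$\Bbbk=\mathbf{C}$ or $\overline{\mathbf{Q}}$, and $D_1,\ldots,D_l$ are non-zero
effective Cartier divisors on $W$. Let $\rho\geqq1$ be the dimension of the
space spanned by their numerical classes. We assume that
$W\setminus\bigcup D_i$ contains a Zariski dense entire curve, or a Zariski dense
integral point set over a number field.
A set of points {\it pierces} a family of divisors if each divisor contains
one of the points.

\begin{theorem}
\label{pierce}
\begin{enumerate}
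\item[(i)] The $D_i$ can be pierced by $\rho+1$ points.
\item[(ii)] If the $D_i$ are nef and $\rho\geqq2$, they can be pierced by $\rho$ points.
\item[(iii)] If the $D_i$ are ample and $\rho=1$, some point lies on at least
$kl/(k+1)$ of them.
\end{enumerate}
\end{theorem}

Part (iii) is a form of the dimension estimate of [NW02].
The deep input is the following.

\begin{theorem}[{[N81], [N98]; [V96], Theorem 0.2}]
\label{BOV}
A closed subvariety of a semi-Abelian variety which contains a Zariski dense
entire curve, or a Zariski dense integral point set over a number field,
is a translate of a semi-Abelian subvariety.
\end{theorem}

Fix a desingularization $\tilde W\to W$, and write $D_i$ for the pull-backs as well.
The entire curve lifts to $\tilde W$, and so does a dense part of the
integral point set. The number $\rho$ does not change.
Let $\cD$ be the $\mathbf{Q}$-vector space of divisors on $\tilde W$ spanned by the
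$D_i$, and let $\cD_0$ be the subspace of numerically trivial ones. Thus
$$
\dim \cD/\cD_0=\rho .
$$

A {\it valuation} will mean a real valuation of $\Bbbk(W)$ which is trivial on
$\Bbbk$; the trivial valuation is allowed. For a valuation $x$ and a Cartier
divisor $\Delta$, let $x(\Delta)$ be the value of a local equation of $\Delta$ at
the center of $x$. This makes $x$ a linear form on $\cD$. We have
$x(D_i)\geqq0$, with strict inequality exactly when $D_i$ contains the center.
Every subvariety of $W$ or $\tilde W$ is the center of a valuation with
integer values.

\begin{lemma}
\label{val}
Every linear form $\xi:\cD_0\to\mathbf{Q}$ is the restriction of a valuation.
\end{lemma}

{\it Proof.}
We may assume $\cD_0\neq0$. A numerically trivial divisor has a multiple
algebraically equivalent to zero. So $\cD_0$ has a basis
$\Delta_1,\ldots,\Delta_e$ of integral divisors with
$$
\cO(\Delta_\mu)\cong\alpha^*P_\mu,\qquad P_\mu\in\mathrm{Pic}^0(A),
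$$
where $\alpha:\tilde W\to A$ is the Albanese map.
The fiber product over $A$ of the $P_\mu$, with their zero sections removed,
is a semi-Abelian variety
$$
1\to\mathbf{G}_m^e\to G\to A\to1 .
$$
Rational sections of the $\alpha^*P_\mu$ with divisors $\Delta_\mu$ define a morphism
$$
\psi:U=\tilde W\setminus\bigcup D_i\longrightarrow G .
$$
Let $A'\subset A$ be an open set over which the $P_\mu$ are trivialized, and let
$z_\mu$ be the resulting fiber coordinates. Then $\psi^*z_\mu$ is an equation
of $\Delta_\mu$ on $\alpha^{-1}(A')$.

We claim that $\psi$ is dominant. By Theorem \ref{BOV}, the closure of
$\psi(U)$ is a translate of a semi-Abelian subvariety $G'$.
Since $\alpha(\tilde W)$ generates $A$, the group $G'$ maps onto $A$.
Hence $G/G'$ is a quotient of $\mathbf{G}_m^e$.
If $G'\neq G$, there is a character $\chi$ of $G$ which is trivial on $G'$
and restricts on $\mathbf{G}_m^e$ to $\prod z_\mu^{c_\mu}$ with $(c_\mu)\neq0$.
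Over each $A'$, the function $\chi$ is the product of $\prod z_\mu^{c_\mu}$ and
a unit of $A'$. As $\chi\circ\psi$ is constant, we get
$\sum c_\mu\Delta_\mu=0$, a contradiction.

Thus $\Bbbk(W)$ contains the purely transcendental extension
$\Bbbk(A)(z_1,\ldots,z_e)$ of $\Bbbk(A)$. On this subfield take the monomial valuation
which is trivial on $\Bbbk(A)$ and gives $z_\mu$ the value $\xi(\Delta_\mu)$.
Extend it to a real valuation $x$ of $\Bbbk(W)$.
The center of $x$ on $\tilde W$ dominates $A$, so $z_\mu$ is a local equation of
$\Delta_\mu$ at its generic point. Hence $x(\Delta_\mu)=\xi(\Delta_\mu)$.
{\it Q.E.D.}

\medskip
{\it Proof of Theorem \ref{pierce}.}
In (i) and (ii) we look for points on $\tilde W$ and then map them to $W$.
For $J\subset\{1,\ldots,l\}$ let $\cD_J$ be the span of the $D_i$, $i\in J$.
We first note that
\begin{equation}
\label{trivial}
\hbox{the }D_i,\ i\in J,\hbox{ can be pierced by }\dim\cD_J\hbox{ points.}
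\end{equation}
Indeed, the multiplicities along prime divisors span the dual of $\cD_J$.
Choose a basis among them, and a point on each of the corresponding prime divisors.

(i) If $\cD_0=0$, then (\ref{trivial}) gives $\rho$ points. Let $\cD_0\neq0$.
Choose a linear form $\xi$ on $\cD_0$ which does not vanish identically on any
of the finitely many non-zero spaces $\cD_J\cap\cD_0$.
By Lemma \ref{val} there are valuations $x$ and $x'$ which restrict to
$\xi$ and $-\xi$. Put
$$
J=\{i:\ x(D_i)=x'(D_i)=0\}.
$$
A point of the center of $x$ and a point of the center of $x'$ together
pierce the $D_i$ with $i\notin J$.

Since $x$ vanishes on $\cD_J$, the choice of $\xi$ gives $\cD_J\cap\cD_0=0$.
The form $x+x'$ vanishes on $\cD_J\oplus\cD_0$. It is not the zero form,
because $x\neq0$ on $\cD$ and both $x$ and $x'$ are non-negative on the $D_i$.
Therefore
\begin{equation}
\label{rest}
\cD_J\cap\cD_0=0,\qquad \dim\cD_J\leqq\rho-1 .
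\end{equation}
Now (i) follows from (\ref{trivial}).

(ii) Here $k\geqq2$. By the Hodge index theorem, two disjoint non-zero nef
effective divisors on $\tilde W$ are numerically proportional.

Suppose first that $\rho=2$. The classes of the $D_i$ span a strictly convex
plane cone. Let $D_1$ and $D_2$ lie on its two edges. They are not proportional,
so they meet. Take a valuation $x$ with integer values and center in $D_1\cap D_2$.
By Lemma \ref{val} there is a valuation $x'$ with $x'=-x$ on $\cD_0$.
Then $x+x'$ is a linear form on $\cD/\cD_0$ which is positive on $D_1$ and $D_2$.
So it is positive on every $D_i$, and two points suffice.

Now let $\rho\geqq3$. By the proof of (i) we may assume that $\cD_0\neq0$ and
that $e=\dim\cD_J$ equals $\rho-1$. We must pierce the $D_i$, $i\in J$, by
$e-1$ points. Each prime component of $\sum_{i\in J}D_i$ defines, by its multiplicity,
a non-zero linear form on $\cD_J$. We claim that two components which
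meet define non-proportional forms.

If not, then each connected component of $\bigcup_{i\in J}D_i$ carries an
effective divisor $B$ such that the part of every $D_i$, $i\in J$, on this
component is a multiple of $B$. A connected component of a nef effective
divisor is nef. So the divisors $B$ are nef and pairwise disjoint, and hence
numerically proportional. By (\ref{rest}) this gives $e\leqq1$, whereas $e\geqq2$.

Take a common point of two components as in the claim. The $D_i$, $i\in J$,
which miss it lie in the kernels of both forms, so they span a space of
dimension at most $e-2$. We conclude by (\ref{trivial}).

(iii) Replace the $D_i$ by positive rational multiples with the same class.
Their differences then span $\cD_0$. So their convex hull $P$ in
$\cD\otimes\mathbf{R}$ is a polytope of dimension $e=\dim\cD_0$.

Suppose that $k>e$. For a subvariety $V\subset W$ let $P_V$ be the convex hull
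of those $D_i$ which do not contain $V$. A valuation with center $V$ is
non-negative on $P$ and vanishes exactly on $P_V$. So $P_V$ is a face of $P$,
possibly empty. If $\dim V>0$ and $D_i\in P_V$, then $D_i$ meets $V$ by ampleness.
A component $V'$ of $V\cap D_i$ has dimension $\dim V-1$, and
$P_{V'}\subsetneq P_V$. Starting from $V=W$, we reach $P_V=\emptyset$ in at most
$e+1\leqq k$ steps. Then all the $D_i$ have a common point.

Suppose that $k\leqq e$. As $P$ has at least $e+1$ vertices, some vertex,
say $D_1$, is equal to at most $l/(e+1)$ of the $D_i$.
Choose $\xi$ with $\xi(D_i-D_1)>0$ whenever $D_i\neq D_1$, and extend it to a
valuation $x$. For these $i$ we have $x(D_i)>x(D_1)\geqq0$.
So the center of $x$ lies on at least $el/(e+1)\geqq kl/(k+1)$ of the divisors.
{\it Q.E.D.}

\section{Integral point sets and an approximation inequality.}

Let $K$ be a number field and $S$ a finite set of its places containing the
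infinite ones. For an effective Cartier divisor $B$ on $X$ let $\lambda_{B,v}$
be a Weil function, $h_B$ the height, and
$m_S(B,P)=\sum_{v\in S}\lambda_{B,v}(P)$.
A set of algebraic points outside $B$ is {\it $(B,S)$-integral} if
$\lambda_{B,v}\leqq c_v$ on it for all $v\notin S$ and all extensions of $v$,
where almost all of the constants $c_v$ are zero.
Unless a degree is mentioned, the points are $K$-rational. On such a set
$$
m_S(B,P)=h_B(P)+O(1).
$$
After $S$ is enlarged, the set consists of $S$-integral points of a model of
$X\setminus B$. In particular, integrality is preserved by morphisms of the
open varieties.

For an entire curve $f$ we write $m_f(R,B)$ and $T_f(R,B)$ for the proximity
function and the order function. They differ by $O(1)$ if $f$ omits $B$.

We use the Subspace Theorem and Cartan's theorem in Vojta's form
([V89], [V97]; see also [Le09]).

\begin{theorem}
\label{sub}
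Let $\mathcal{B}$ be a finite set of bases of the linear forms on
$\mathbf{P}^{M-1}$. There is a finite union $Z_0$ of hyperplanes, depending only
on $\mathcal{B}$, with the following properties.
\begin{enumerate}
\item[(i)] If the forms are defined over $K$, then for every $S$ the inequality
$$
\sum_{v\in S}\max_{\mathbf{b}\in\mathcal{B}}\sum_{\sigma\in\mathbf{b}}
\lambda_{(\sigma),v}(P)\leqq(M+1)h(P)+O(1)
$$
holds for $P\in\mathbf{P}^{M-1}(K)\setminus Z_0$.
\item[(ii)] For a non-constant entire curve $f$ not contained in $Z_0$,
$$
\int_0^{2\pi}\max_{\mathbf{b}\in\mathcal{B}}\sum_{\sigma\in\mathbf{b}}
\lambda_{(\sigma)}(f(Re^{i\theta}))\frac{d\theta}{2\pi}\leqq(M+1)T_f(R)+O(1)
$$
for all $R$ outside a set of finite measure.
\end{enumerate}
\end{theorem}

In the rest of this section $D_1,\ldots,D_q$ are arbitrary non-zero effective
Cartier divisors in general position on $X$, and $L$ is an ample divisor. Put
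$$
\beta(L,D_i)=\frac1{L^n}\int_0^\infty\vol(L-sD_i)\,ds ,
$$
where $\vol$ is the volume function (see [La04]).

\begin{proposition}
\label{approx}
For every $\epsilon>0$ there is a proper Zariski closed subset $Z\subset X$,
independent of $K$, $S$ and $f$, such that
$$
\sum_{i=1}^q\beta(L,D_i)\,m_S(D_i,P)\leqq(1+\epsilon)h_L(P)+O(1),
\qquad P\in X(K)\setminus Z ,
$$
and such that every non-constant entire curve $f$ not contained in $Z$ satisfies
$$
\sum_{i=1}^q\beta(L,D_i)\,m_f(R,D_i)\leqq(1+\epsilon)T_f(R,L)+O(1)
$$
for all $R$ outside a set of finite measure.
\end{proposition}

This is the inequality of Ru and Vojta [RV20], which rests on Autissier's
filtrations [A11]. They assume that the local equations of the $D_i$ form regular
sequences. General position implies this on a Cohen--Macaulay variety, but not on
an arbitrary one. We follow their proof, with the next lemma in place of
that assumption.

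\begin{lemma}
\label{local}
Let $p\in X(\Bbbk)$ and $I=\{i:p\in D_i\}$. There are a Zariski open neighborhood
$V$ of $p$ missing the other $D_i$, equations $y_i$ of $D_i$ on $V$ for $i\in I$, and
a non-zero $c\in\cO(V)$, with the following property.
For every $N\geqq1$ and $a\in\mathbf{Z}_{\geqq0}^I$ there are a basis
$\sigma_1,\ldots,\sigma_M$ of $H^0(X,NL)$ and vectors
$b_1,\ldots,b_M\in\mathbf{Z}_{\geqq0}^I$ such that:
\begin{enumerate}
\item[(i)] on $V$, the section $c\sigma_\mu$ lies in $\mathfrak{b}_\mu\cO(NL)$, where
$\mathfrak{b}_\mu$ is the ideal generated by the monomials $y^b$ with
$a\cdot b\geqq a\cdot b_\mu$;
\item[(ii)] $\sum_\mu b_{\mu i}\geqq\sum_{s\geqq1}h^0(NL-sD_i)$ for each $i\in I$.
\end{enumerate}
\end{lemma}

{\it Proof.}
By general position, local equations of the $D_i$, $i\in I$, extend to a system of
parameters $y_1,\ldots,y_n$ at $p$. Take an affine neighborhood $V_0$ of $p$ on which
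the $y_i$ are regular, $L$ is trivial, $D_i=(y_i)$ for $i\in I$, and
the other $D_i$ are absent.
The map $y:V_0\to\mathbf{A}^n$ is quasi-finite at $p$.
By [St, Tag 02LK] there are an \'etale neighborhood $(Y,o)$ of the origin and an
open set $V'\subset V_0\times_{\mathbf{A}^n}Y$ which contains $(p,o)$ and is finite
over $Y$. We shrink $Y$ so that it is affine and so that, for every $J\subset I$,
the smooth subvariety $\{y_i=0,\ i\in J\}$ of $Y$ is irreducible.
Let $V$ be the image of $V'$ in $V_0$.

Being \'etale over $V_0$, the scheme $V'$ is reduced of pure dimension $n$.
So $\cO(V')$ is a finite torsion-free $\cO(Y)$-module.
Choose $w_1,\ldots,w_e\in\cO(V')$ which form a basis over $\Bbbk(Y)$.
There is a non-zero $c\in\cO(Y)$ with
$$
c\,\cO(V')\subset\bigoplus_\tau\cO(Y)w_\tau .
$$
As $c$ is algebraic over $\Bbbk(y)$, it divides a non-zero polynomial in $y$.
We replace $c$ by this polynomial.

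For $\sigma\in H^0(X,NL)$ write $c\sigma=\sum g_\tau(\sigma)w_\tau$, and expand
the $g_\tau(\sigma)\in\cO(Y)$ in power series in $y$ at $o$.
This embeds $H^0(X,NL)$ linearly into $\bigoplus_\tau\Bbbk[[y]]w_\tau$.
Extend $a$ by zeros to $\mathbf{Z}^n$. Order the monomials $y^bw_\tau$ first by
$a\cdot b$, then by total degree, and then arbitrarily. This is a well-ordering.
Choose a basis $\sigma_\mu$ whose smallest monomials are distinct, and let $b_\mu$
be the $I$-part of the exponent of the smallest monomial of $\sigma_\mu$.

If $\sigma\in H^0(X,NL-sD_i)$, then every monomial of $\sigma$ is divisible by
$y_i^s$. The non-zero elements of this subspace have $h^0(NL-sD_i)$ distinct smallest
monomials, and these occur among the smallest monomials of the $\sigma_\mu$. Hence
$$
\#\{\mu:\ b_{\mu i}\geqq s\}\geqq h^0(NL-sD_i).
$$
Summing over $s\geqq1$ gives (ii).

By construction, $g_\tau(\sigma_\mu)$ lies in $\mathfrak{b}_\mu\Bbbk[[y]]$,
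and hence in $\mathfrak{b}_\mu\cO_{Y,o}$. Since $Y$ is \'etale over $\mathbf{A}^n$,
the associated primes of $\mathfrak{b}_\mu\cO(Y)$ are among the ideals of the
irreducible subvarieties $\{y_i=0,\ i\in J\}$. All of these pass through $o$. So
$g_\tau(\sigma_\mu)\in\mathfrak{b}_\mu\cO(Y)$, and
$c\sigma_\mu\in\mathfrak{b}_\mu\cO(V')$. As $V'\to V$ is faithfully flat,
(i) follows.
{\it Q.E.D.}

\medskip
{\it Proof of Proposition \ref{approx}.}
Write $\beta_i=\beta(L,D_i)$. Cover $X$ by finitely many open sets $V$ from
Lemma \ref{local}. Write each of the corresponding functions $c$ as a quotient of
sections of a multiple of $L$, and let $C$ be the sum of the divisors of the
numerators. Then $-\log|c|_v\leqq\lambda_{C,v}+O(1)$. There is a constant $\kappa$
such that, off $C+D$,
\begin{equation}
\label{error}
m_S(C,P)+\sum_i m_S(D_i,P)\leqq\kappa\,h_L(P)+O(1).
\end{equation}
Both $C$ and $\kappa$ are independent of the choices which follow.

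Fix a small $\eta>0$ and a large integer $Q$. Take $N$ large and divisible,
so that $NL$ is very ample and, with $M=h^0(NL)$,
\begin{equation}
\label{riemann}
\sum_{s\geqq1}h^0(NL-sD_i)\geqq(\beta_i-\eta)NM\qquad(1\leqq i\leqq q).
\end{equation}
This is possible by comparison with lower Riemann sums for $\beta_i$.
Let $\mathcal{B}$ be the finite set of bases given by Lemma \ref{local} for our sets
$V$ and all $a\in\{0,\ldots,Q\}^I$. In the arithmetic case we enlarge $K$ so that
all these data are defined over it.

Fix $v\in S$, and normalize the functions $\lambda_i=\lambda_{D_i,v}$ to be
non-negative. The space $X(K_v)$ is a finite union of compact sets,
each contained in one of the $V$. Let $P\notin C\cup D$ lie in one of them.
There $\lambda_i=-\log|y_i|_v+O(1)$ for $i\in I$, and $\lambda_i=O(1)$ for
$i\notin I$. Put
$$
\Lambda=\sum_{i=1}^q\lambda_i(P),\qquad
a_i=\lfloor Q\lambda_i(P)/\Lambda\rfloor\quad(i\in I),
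$$
with $a=0$ if $\Lambda=0$. Then
$\lambda_i(P)\geqq a_i\Lambda/Q\geqq\lambda_i(P)-\Lambda/Q$.
For the basis attached to $a$, Lemma \ref{local}, (i), gives
$$
\lambda_{(\sigma_\mu),v}(P)\geqq\frac\Lambda Q\,a\cdot b_\mu-\lambda_{C,v}(P)-O(1).
$$
Sum over $\mu$, and use Lemma \ref{local}, (ii), and (\ref{riemann}). We obtain
\begin{align*}
\frac1{NM}\max_{\mathbf{b}\in\mathcal{B}}\sum_{\sigma\in\mathbf{b}}
\lambda_{(\sigma),v}(P)
\geqq{}&\sum_i\beta_i\lambda_i(P)
-\Bigl(\eta+\frac1Q\sum_i\beta_i\Bigr)\Lambda\\
&-\frac1N\lambda_{C,v}(P)-O(1).
\end{align*}
Now embed $X$ by $|NL|$, sum over $v\in S$, and apply Theorem \ref{sub} and
(\ref{error}). Outside $Z=C\cup D\cup(X\cap Z_0)$ this gives
$$
\sum_i\beta_im_S(D_i,P)\leqq
\Bigl(1+\frac1M+\kappa\Bigl(\eta+\frac1Q\sum_i\beta_i+\frac1N\Bigr)\Bigr)h_L(P)+O(1).
$$
The coefficient is at most $1+\epsilon$ for suitable $\eta$, $Q$ and $N$.

For entire curves, the same pointwise inequality holds on $X(\mathbf{C})$.
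We integrate it over circles. The First Main Theorem takes the place of
(\ref{error}), and Theorem \ref{sub}, (ii), finishes the proof.
{\it Q.E.D.}

\section{Proofs.}

We return to the notation of \S1, and treat entire curves and integral points
together. Finite extensions of the number field are made without comment.

\medskip
{\it (a) Proof of Theorem \ref{main}.}

Put $k=\dim W$ and
$$
T=\{j:\ E_j|_W\not\equiv0\},\qquad t=\#T,\qquad
I=\{i:\ a_{ij}>0\hbox{ for some }j\in T\}.
$$
Since $\sum E_j$ is ample, $t\geqq1$. Applying (\ref{spread}) to the complement
of $T$, we get
\begin{equation}
\label{many}
\#I\geqq\frac qr\,t>mt .
\end{equation}
Let $I_0$ be the set of $i\in I$ with $D_i\supset W$, and let $I_1=I\setminus I_0$.
As $\#I_0\leqq m$, the set $I_1$ is not empty.

A sum of nef classes is non-zero if one of the summands is. So for $i\in I_1$ the
restriction $D_i|_W$ is a non-zero effective nef divisor.
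The classes of these divisors lie in the span of the $E_j|_W$, $j\in T$.
Hence they span a space of dimension $\rho\leqq t$.

Suppose that $t\geqq2$. By Theorem \ref{pierce}, (i) and (ii), the $D_i$ with $i\in I_1$
are pierced by $\max(2,\rho)\leqq t$ points of $W$. These points lie on the
$D_i$ with $i\in I_0$ as well. Thus $\#I\leqq mt$, contrary to (\ref{many}).

Therefore $T=\{j\}$ for some $j$. Then $E_j|_W$ is ample, and the $D_i|_W$, $i\in I_1$,
are ample and numerically proportional. By Theorem \ref{pierce}, (iii),
$$
m\geqq\#I_0+\frac k{k+1}\#I_1\geqq\frac k{k+1}\cdot\frac qr .
$$
This is the inequality $k(q-mr)\leqq mr$.

\medskip
{\it (b) Proof of Corollary \ref{hyp}.}

If $q>2mr$, then $mr/(q-mr)<1$, so there is no exceptional subvariety.
The Zariski closure of an infinite integral point set has a component of positive
dimension, and this component would be exceptional. This proves (ii).

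For the same reason, every entire curve in a stratum
$\bigcap_{i\in J}D_i\setminus\bigcup_{i\notin J}D_i$ is constant, including the
case $J=\emptyset$. By Green's criterion ([G77]; [Ko98], Theorem (3.6.13)), this
implies (i).

For (iii) we pass to symmetric products, as in [Le09]. It suffices to consider
points of a fixed degree $e\leqq d$. Let $X^{(e)}$ be the $e$-th symmetric
product of $X$. For a Cartier divisor $B$ on $X$, the divisor
$\sum_\mu\mathrm{pr}_\mu^*B$ on $X^e$ descends to a Cartier divisor $B^{(e)}$,
since locally it has a symmetric equation.
Nefness, ampleness and numerical equivalence can be tested on $X^e$.
So the $E_j^{(e)}$ and $D_i^{(e)}$ satisfy the assumptions of \S1, with the same
numbers $a_{ij}$. At most $em$ of the $D_i^{(e)}$ have a common point.

Send a point of degree $e$ to the sum of its conjugates. This map is
finite-to-one, and it carries a $(D,S)$-integral set to a $(D^{(e)},S)$-integral
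subset of $X^{(e)}(K)$. Now apply (ii), with $em$ in place of $m$.

\medskip
{\it (c) Proof of Theorem \ref{quasi}.}

Fix $j$, and put
$$
E'=\sum_{j'\neq j}E_{j'},\qquad I_j=\{i:\ a_{ij}>0\}.
$$
Let $\nu$ be the largest integer with $E'^{\,\nu}\cdot E_j^{\,n-\nu}>0$.
It exists because $E_j+E'$ is ample. We claim that
\begin{equation}
\label{count}
\#I_j>n-\nu+1 .
\end{equation}
If $E'\not\equiv0$, then $E'\cdot(E_j+E')^{n-1}>0$, so $\nu\geqq1$. Also
$\#I_j\geqq q/r>n$ by (\ref{spread}).
If $E'\equiv0$, then $I_j$ contains every index, because no $D_i$ is numerically
trivial. In this case $\#I_j=q\geqq n+2$. This proves (\ref{count}).

For a positive integer $u$ consider the ample divisor $L=E_j+uE'$.
Let $i\in I_j$ and $\gamma=\max_{j'}a_{ij'}/a_{ij}$. If $u\geqq\gamma$ and
$0\leqq s\leqq1/a_{ij}$, then $L-sD_i$ is numerically the sum of
$(1-sa_{ij})E_j+(u-\gamma)E'$ and another nef class. Hence
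$$
\frac{\vol(L-sD_i)}{L^n}\geqq
\frac{\bigl((1-sa_{ij})E_j+(u-\gamma)E'\bigr)^n}{(E_j+uE')^n}.
$$
As $u\to\infty$, the right side tends to $(1-sa_{ij})^{n-\nu}$, uniformly in $s$.
Integrating, we find
$$
\liminf_{u\to\infty}\ a_{ij}\,\beta(L,D_i)\geqq\frac1{n-\nu+1}.
$$
By (\ref{count}) we can fix $u$ and $\epsilon>0$ so that, with $L_j=E_j+uE'$,
\begin{equation}
\label{gain}
\sum_{i=1}^qa_{ij}\,\beta(L_j,D_i)>1+\epsilon .
\end{equation}
Let $Z_j$ be the set given by Proposition \ref{approx} for $L_j$ and $\epsilon$,
and put $Z=Z_1\cup\cdots\cup Z_r$.

Suppose that a $(D,S)$-integral point set has infinitely many points outside $Z$.
Then its Zariski closure has a component $W\not\subset Z$ of positive dimension.
This $W$ is exceptional. By Theorem \ref{main} with $m=n$, only one $E_j$ is
numerically non-trivial on $W$. So on $W$ the divisor $E_j$ is ample,
$L_j\equiv E_j$ and $D_i\equiv a_{ij}E_j$.

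Let $P$ run through our integral points in $W\setminus Z$. Then
$h_{E_j}(P)\to\infty$, and
$$
m_S(D_i,P)=(a_{ij}+o(1))\,h_{E_j}(P),\qquad h_{L_j}(P)=(1+o(1))\,h_{E_j}(P).
$$
Proposition \ref{approx} now contradicts (\ref{gain}).

If $f$ is a non-constant entire curve in $X\setminus D$ which is not contained in $Z$,
let $W$ be its Zariski closure. The same argument applies, with $m_f$ and $T_f$ in
place of $m_S$ and $h$.

\begin{remark}
\label{sharp}{\rm
Let $n\geqq2$. For $r=1$ the optimality of the bounds is shown by hyperplanes in
$\mathbf{P}^n$ ([Fu72], [G72]). Let $r\geqq2$. In both examples below, $q/r$ of the
divisors are assigned the class $E_j$ for each $j$, so that (\ref{spread}) holds.

(i) Theorem \ref{quasi} fails for $q=nr$.
Let $X=\mathbf{P}^{n-1}\times\mathbf{P}^1$, $E_1=\cO(1,0)$ and
$E_2=\cdots=E_r=\cO(0,1)$. Take the pull-backs of the $n$ coordinate hyperplanes,
and $n(r-1)$ distinct fibers over $\mathbf{P}^1$. They are in general position.
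Every other fiber meets $X\setminus D$ in $\mathbf{G}_m^{n-1}$. This torus has dense
entire curves, and dense integral points for suitable $K$ and $S$.

(ii) The estimate of Theorem \ref{main} is attained for $m=n$ and $q=lr$,
where $n+2\leqq l\leqq2n$. We start from the construction of Fujimoto and Green.
Put $k=\lfloor n/(l-n)\rfloor<n$, and take hyperplanes $H_1,\ldots,H_l$ of
$\mathbf{P}^n$ in general position. Divide them into $k+1$ groups, each with at least
$l-n$ members. For each group choose a point which lies on all the $H_i$ outside the
group and on none inside it. These points span a linear space $W$ with
$W\setminus\bigcup H_i\cong\mathbf{G}_m^k$.

Choose a hyperplane $H_0\supset W$ and a general hyperplane $\Pi$ of $H_0$.
Let $X$ be the blow-up of $\mathbf{P}^n$ along $\Pi$, with its projection to
$\mathbf{P}^1$. Let $E_1$ be the pull-back of a hyperplane, and let
$E_2=\cdots=E_r$ be a fiber. As divisors take the pull-backs of the $H_i$ and
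$l(r-1)$ general fibers. Since $\Pi$ contains no non-empty intersection of the
$H_i$, they are in general position.

The strict transform of $W$ is isomorphic to $W$ and lies in the fiber given by
$H_0$. So it meets $X\setminus D$ in $\mathbf{G}_m^k$, where
$k=\lfloor nr/(q-nr)\rfloor$.
The case $l=2n$ shows that Corollary \ref{hyp}, (i) and (ii), fail for $q=2nr$.}
\end{remark}

\section*{\centerline{\normalsize\it References}}

{\small
\begin{itemize}
\setlength{\itemsep}{-2pt}
\item[{[A11]}]
P. Autissier, Sur la non-densit\'e des points entiers,
Duke Math.\ J. {\bf 158} (2011), 13--27.
\item[{[Fu72]}]
H. Fujimoto, Extensions of the big Picard's theorem,
Tohoku Math.\ J. {\bf 24} (1972), 415--422.
\item[{[G72]}]
M. Green, Holomorphic maps into complex projective space omitting hyperplanes,
Trans.\ Amer.\ Math.\ Soc.\ {\bf 169} (1972), 89--103.
\item[{[G77]}]
M. Green, The hyperbolicity of the complement of $2n+1$ hyperplanes in general
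position in $\mathbf{P}_n$, and related results,
Proc.\ Amer.\ Math.\ Soc.\ {\bf 66} (1977), 109--113.
\item[{[HL20]}]
G. Heier and A. Levin, On the degeneracy of integral points and entire curves in
the complement of nef effective divisors, J. Number Theory {\bf 217} (2020), 301--319.
\item[{[HL21]}]
G. Heier and A. Levin, A generalized Schmidt subspace theorem for closed subschemes,
Amer.\ J. Math.\ {\bf 143} (2021), 213--226.
\item[{[Ko98]}]
S. Kobayashi, Hyperbolic Complex Spaces, Grundlehren Math.\ Wiss.\ {\bf 318},
Springer-Verlag, Berlin, 1998.
\item[{[La04]}]
R. Lazarsfeld, Positivity in Algebraic Geometry I, II, Springer-Verlag, Berlin, 2004.
\item[{[Le09]}]
A. Levin, Generalizations of Siegel's and Picard's theorems,
Ann.\ of Math.\ {\bf 170} (2009), 609--655; arXiv:math/0503699.
\item[{[N81]}]
J. Noguchi, Lemma on logarithmic derivatives and holomorphic curves in algebraic
varieties, Nagoya Math.\ J. {\bf 83} (1981), 213--233.
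\item[{[N98]}]
J. Noguchi, On holomorphic curves in semi-Abelian varieties,
Math.\ Z. {\bf 228} (1998), 713--721.
\item[{[NW02]}]
J. Noguchi and J. Winkelmann, Holomorphic curves and integral points off divisors,
Math.\ Z. {\bf 239} (2002), 593--610.
\item[{[RV20]}]
M. Ru and P. Vojta, A birational Nevanlinna constant and its consequences,
Amer.\ J. Math.\ {\bf 142} (2020), 957--991.
\item[{[RW91]}]
M. Ru and P.-M. Wong, Integral points of
$\mathbf{P}^n-\{2n+1\hbox{ hyperplanes in general position}\}$,
Invent.\ Math.\ {\bf 106} (1991), 195--216.
\item[{[St]}]
The Stacks Project, {\tt https://stacks.math.columbia.edu}.
\item[{[V89]}]
P. Vojta, A refinement of Schmidt's subspace theorem,
Amer.\ J. Math.\ {\bf 111} (1989), 489--518.
\item[{[V96]}]
P. Vojta, Integral points on subvarieties of semiabelian varieties, I,
Invent.\ Math.\ {\bf 126} (1996), 133--181.
\item[{[V97]}]
P. Vojta, On Cartan's theorem and Cartan's conjecture,
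Amer.\ J. Math.\ {\bf 119} (1997), 1--17.
\end{itemize}
}

\end{document}
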